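\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qpbar}{\bar{\mathbb{Q}}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}

\title[Multiplicity of the Hecke eigenvalues in all weights]{Newforms that are dihedral at $p$ and the multiplicity of the Hecke eigenvalues in all weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be any prime and let $N$ be prime to $p$. We prove that, up to twist, only finitely many non-CM newforms of weight at least $2$ and level dividing $Np^{\infty}$ have a $p$-adic Galois representation that is potentially abelian at $p$. In particular, only finitely many non-CM newforms of level $N$ are killed by the Hecke operator $\mathcal{T}_p$, which is a conjecture of Sardari. We also show that a nonzero number occurs $O(\log^*X)$ times as an eigenvalue of $\mathcal{T}_p$ in all the weights up to $X$ together. The same holds for a nonzero normalized eigenvalue if $p\geq 8N$.
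\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
The cuspidal spectrum of the Laplacian on the modular surface is expected to be simple. However, the trace formula saves only a logarithm over the trivial bound on the multiplicity of an eigenvalue, because it cannot isolate a representation of Plancherel measure zero. The same difficulty appears at a finite place, where more arithmetic is available. This is the problem that we study.

Fix an integer $N\geq 1$ and a prime $p\nmid N$. Let $S_{k,\chi}(N)$ be the space of cusp forms of weight $k$, level $N$ and nebentypus $\chi$. The Hecke operator acts on $f=\sum a_nq^n$ by
\[
\mathcal{T}_p(f)=\sum_{n\geq 1}a_{np}q^n+\chi(p)p^{k-1}\sum_{n\geq1}a_nq^{np}.
\]
We write $m_p(\lambda,k,\chi,N)$ for the dimension of its $\lambda$-eigenspace. The trivial bound is $O(k)$, and the trace formula gives $O(k/\log k)$; see \cite{Serre,MS}. Sardari \cite{Sardari} showed that $m_p(0,k,\chi,N)$ is bounded independently of $k$ when $p\geq5$ and $k$ is even. He also records an argument of Calegari which bounds $m_p(\lambda,k,\chi,N)$ for a fixed $\lambda\neq0$.

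A newform with complex multiplication (CM) by a field in which $p$ is inert has $a_p=0$. Let $m_{p,\mathrm{CM}}(0,k,\chi,N)$ be the contribution to $m_p(0,k,\chi,N)$ of the CM newforms and of the oldforms that they generate. Sardari \cite[Conjecture 1.2]{Sardari} conjectured that, for every $p$ and $N$, there is no other contribution once $k$ is large. Calegari and Sardari \cite{CS} proved this for $p>2$ and those weights $k$ for which $k$ is even or $(p+1)/2\nmid k-1$. They also treated $p=2$ when $N=1$. Their argument needs modularity lifting theorems which do not apply in the other cases. For example, it leaves out all odd weights when $p=3$.

The condition $a_p(f)=0$ forces the $p$-adic Galois representation $\rho_f$ to be dihedral at $p$. We say that $f$ is \emph{potentially abelian at $p$} if $\rho_f$ has abelian image on some open subgroup of the decomposition group at $p$. Our main theorem covers all such forms. It has no hypothesis on $p$, on the parity of the weight or on the residual representation, and it lets the power of $p$ in the level vary together with the weight.

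\begin{thm}\label{mainthm}
Let $p$ be any prime and suppose that $p\nmid N$. Consider the non-CM newforms of all weights $k\geq2$ whose level divides $Np^r$ for some $r\geq 0$. Up to twisting by Dirichlet characters of $p$-power conductor, only finitely many of them are potentially abelian at $p$.
\end{thm}

Let $\pi_p(f)$ be the representation of $\GL_2(\Q_p)$ attached to $f$. Theorem~\ref{mainthm} applies whenever $\pi_p(f)$ is a principal series $\Ind(\mu\otimes\mu\eta)$, where $\mu,\eta$ are characters of $\Q_p^{\times}$ and $\eta$ has order $2$. These are the $p$-adic analogues of the limits of discrete series of $\GL_2(\mathbb{R})$. The character $\eta$ may be ramified.

\begin{cor}\label{limits}
Among the newforms in Theorem~\ref{mainthm}, only finitely many up to twist have a local component $\pi_p(f)=\Ind(\mu\otimes\mu\eta)$ with $\eta$ of order $2$.
\end{cor}

The unramified case is Sardari's conjecture.

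\begin{cor}\label{sardari}
For every prime $p$ and every $N$ prime to $p$, there is $k_0=k_0(p,N)$ such that
\[
m_p(0,k,\chi,N)=m_{p,\mathrm{CM}}(0,k,\chi,N)
\]
for all $k\geq k_0$ and all $\chi$. For fixed $p,\chi,N$ and $k\geq k_0$, this number depends only on $k$ modulo $12$.
\end{cor}

Exceptions do occur: there is a non-CM newform of level $95$ and weight $4$ with $a_2=0$; see \cite[Section 1.2]{CS}. As in that paper, our proof does not give an effective value of $k_0$.

Theorem~\ref{mainthm} includes the forms for which $\rho_f$ splits at $p$. Greenberg has asked whether all of these have CM. In the split case the finiteness goes back, under some hypotheses, to Ghate and Vatsal \cite{GV}; see also the work of Hida \cite{Hida13} and Zhao \cite{Zhao}. Our main contribution is the dihedral case.

Next, we turn to the nonzero eigenvalues. Let $\log^*X$ be the number of times that one has to apply the logarithm to $X$ to reach a number at most $1$. A bound for each separate weight gives $O(X)$ for the sums below.

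\begin{thm}\label{nonzero}
Fix $N$, $\chi$, a prime $p\nmid N$ and a complex number $\lambda\neq0$.
\begin{enumerate}
\item We have
\[
\sum_{k\leq X}m_p(\lambda,k,\chi,N)=O(\log^*X).
\]
\item Suppose that $p\geq 8N$, or that $p\geq5$, $N$ is squarefree and $\chi$ is trivial. Then
\[
\sum_{k\leq X}m_p\big(\lambda p^{(k-1)/2},k,\chi,N\big)=O(\log^*X).
\]
\end{enumerate}
The implicit constants depend on $p$, $N$ and $\lambda$.
\end{thm}

Finally, we expect the following.

\begin{conj}
Both sums in Theorem~\ref{nonzero} are bounded as $X\to\infty$, for all $p\nmid N$.
\end{conj}

We do not prove this conjecture. In the cases covered by Theorem~\ref{nonzero}, our proof shows that it can fail only if one of finitely many $p$-adic integers $\kappa$ satisfies $v_p(k-\kappa)\geq ck$ for some $c>0$ and infinitely many $k$. We do not know how to exclude this.

\subsection{Outline of the proof}
We follow the strategy of \cite{Sardari,CS}, where the idea of imposing the dihedral condition at $p$ is due to Calegari. Infinitely many forms that are dihedral at $p$ give a one-parameter family of such representations. If the family is finite over weight space, then it has infinitely many specializations of weight one. When these have finite image, almost all of them are induced from a quadratic field, and then so is the family. This use of weight one comes from Ghate and Vatsal \cite{GV}.

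The hypotheses of \cite{Sardari,CS} arise because the family is taken in a global deformation ring. We take it instead in a quotient $\T$ of the Hecke algebra of completed cohomology, so that all of its points are pro-modular from the start. Two deep results of Pan \cite{Pan}, completed for $p=2,3$ by Pa\v{s}k\=unas and Tung \cite{PT}, then replace the modularity lifting theorems. The first makes $\T$ finite over the subring generated by the traces at $p$. The second shows that the points of weight one are classical. Neither depends on the residual representation. We also define the dihedral locus by the vanishing of traces, which needs no residual decomposition and treats all quadratic extensions of $\Q_p$ alike.

For Theorem~\ref{nonzero}, we show that every weight $k$ which occurs is exponentially close to one of finitely many $p$-adic integers. In part (1) this follows quickly from Coleman's theory. In part (2), $\rho_f$ is very close to the dihedral locus by a theorem of Berger, Li and Zhu. We determine the scheme structure of this locus along its CM components, using the finiteness of class groups. We then show that the Galois conjugates of $f$ cannot all be so close to those components. This last step uses Corollary~\ref{sardari} at auxiliary primes.

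\subsection{Notations}
We regard $\bar\Q$ as a subfield of $\mathbb{C}$ and fix an embedding $\bar\Q\to\Qpbar$. The valuation $v_p$ is normalized by $v_p(p)=1$. Let $S$ be the set of primes dividing $Np$, and let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $\infty$. For a quadratic subfield $F$ of this extension, $G_F\subset G_S$ is the corresponding subgroup and $\eta_F$ is its quadratic character. There are finitely many such $F$. We write $G_K$ for the absolute Galois group of a finite extension $K/\Q_p$, and put $G_p:=G_{\Q_p}$, with inertia subgroup $I_p$.

Let $\varepsilon$ be the $p$-adic cyclotomic character, and let $\mathcal{X}$ be the group of continuous characters $G_S\to\Qpbar^{\times}$ that factor through $\varepsilon$. Let $\Q_{p^2}$ be the unramified quadratic extension of $\Q_p$, and let $\varepsilon_2:G_{\Q_{p^2}}\to\Z_{p^2}^{\times}$ be its Lubin--Tate character for the uniformizer $p$.

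We write $\mathcal{N}$ for the set of newforms of weight at least $2$ and level dividing $Np^r$ for some $r$. For $f\in\mathcal{N}$ of weight $k$ and nebentypus $\chi$, the representation $\rho_f:G_S\to\GL_2(\Qpbar)$ is irreducible, with $\tr\rho_f(\Frob_\ell)=a_\ell(f)$ for $\ell\notin S$ and $\det\rho_f=\chi\varepsilon^{k-1}$. Its Hodge--Tate weights are $0$ and $k-1$. The form $f$ has CM if and only if $\tr\rho_f$ vanishes outside $G_F$ for some quadratic field $F$; see \cite{Ribet}.

Finally, $E$ is a sufficiently large finite extension of $\Q_p$ in $\Qpbar$, with ring of integers $\OO$. A \emph{point} of a profinite $\OO$-algebra is a continuous $\OO$-algebra homomorphism to $\Qpbar$.

\section{Modular forms that are dihedral at $p$}

\begin{lem}\label{dichotomy}
Suppose that $f\in\mathcal{N}$ is potentially abelian at $p$. Then $\rho_f|_{G_p}$ is either a sum of two characters, or is induced from a character of $G_K$ for a quadratic extension $K/\Q_p$.
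\end{lem}
\begin{proof}
Choose an open normal subgroup $H\subset G_p$ with abelian image. The two Jordan--H\"older characters of $\rho_f|_H$ are distinct, since their Hodge--Tate weights differ. So some element of $H$ has distinct eigenvalues, and its two eigenlines are exactly the $H$-stable lines. The group $G_p$ either fixes both of them or permutes them transitively.
\end{proof}

In the crystalline case, the next lemma is due to Breuil \cite[Proposition 3.1.2]{Breuil}.

\begin{lem}\label{selftwist}
Let $f\in\mathcal{N}$ and suppose that $\pi_p(f)=\Ind(\mu\otimes\mu\eta)$ with $\eta$ of order $2$. Then $f$ is potentially abelian at $p$.
\end{lem}
\begin{proof}
By \cite{Saito}, $V:=\rho_f|_{G_p}$ is potentially crystalline, and its Weil--Deligne representation has the form $\mu'\oplus\mu'\eta$. So $V$ is described by a sum $D_1\oplus D_2$ of two rank one $\varphi$-modules with descent data, together with a Hodge line in the plane $D_{\mathrm{dR}}(V)$. The modules $D_1$ and $D_2$ have the same slope, and the Hodge--Tate weights are distinct. By weak admissibility, the Hodge line is not one of the two lines defined by $D_1$ and $D_2$. The diagonal automorphisms of $D_1\oplus D_2$ act transitively on the remaining lines. Hence $V$ is determined by its Weil--Deligne representation and its Hodge--Tate weights.

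These invariants are the same for $V$ and $V\otimes\eta$, so $V\cong V\otimes\eta$. The isomorphism is a non-scalar matrix which commutes with $\rho_f(\ker\eta)$, and the centralizer of a non-scalar $2\times2$ matrix is commutative.
\end{proof}

\subsection{Representations modulo powers of $p$}
For Theorem~\ref{nonzero} we need the following result, which says that a form of large slope is nearly dihedral at $p$.

\begin{thm}[Breuil, Berger--Li--Zhu]\label{blz}
Let $f$ be a newform of weight $k\geq2$, nebentypus $\chi$ and level prime to $p$.
\begin{enumerate}
\item The semisimplification of $\rho_f|_{G_p}$ depends only on $k$, $\chi(p)$ and $a_p(f)$.
\item Suppose that $e:=v_p(a_p(f))-\lfloor (k-2)/(p-1)\rfloor>0$. There is an unramified character $\mu$ of $G_p$ such that, for every $\sigma\in G_p$,
\[
v_p\Big(\tr\rho_f(\sigma)-\mu(\sigma)\tr\big(\Ind_{G_{\Q_{p^2}}}^{G_p}\varepsilon_2^{k-1}\big)(\sigma)\Big)\geq e.
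\]
\end{enumerate}
\end{thm}
\begin{proof}
See \cite[Propositions 3.1.1 and 3.1.2]{Breuil} and \cite[Sections 4.1 and 4.2]{BLZ}; the congruence is in the remark following the main theorem of the latter. For the ordinary case of (1), see \cite{Wiles}.
\end{proof}

\section{Hecke algebras and deformation rings}

\subsection{Completed cohomology}
Let $\tilde H^1(\OO)$ and $\tilde H^1(E/\OO)$ be the completed cohomology groups of the modular curves of tame level $\Gamma_1(N)$. Let $\tilde\T$ be the completed $\OO$-algebra generated by the Hecke operators at the primes outside $S$; see \cite[Section 6.1]{Pan}. It is a finite product of complete noetherian local rings with finite residue fields. Each point $x$ of $\tilde\T$ has an associated semisimple representation $\rho_x:G_S\to\GL_2(\Qpbar)$. We take $E$ so large that the residual representations, and the constituents of their restrictions to $G_p$, are defined over its residue field.

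\begin{thm}[Pan, Pa\v{s}k\=unas--Tung]\label{pan}
The following statements hold for every prime $p$.
\begin{enumerate}
\item Let $x$ be a point of $\tilde\T$. If $\rho_x$ is irreducible and $\rho_x|_{G_p}$ is Hodge--Tate with weights $0,0$, then $\rho_x$ comes from a modular form of weight one. In particular, it has finite image.
\item Let $\mathfrak{m}$ be a maximal ideal of $\tilde\T$, and let $R_p$ be the universal pseudodeformation ring of the restriction to $G_p$ of its residual representation. Let $\zeta:\Q_p^\times\to\OO^\times$ be a continuous character. Let $H$ be the part of $\tilde H^1(E/\OO)_{\mathfrak{m}}$ on which the centre of $\GL_2(\Q_p)$ acts by $\zeta$, and suppose that $H\neq0$. Then:
\begin{enumerate}
\item $H$ is admissible, and lies in a single block $\mathfrak{B}$ of the category of smooth locally finite representations with central character $\zeta$;
\item $\mathfrak{B}$ is anti-equivalent to the category of pseudocompact modules over an $R_p$-algebra $E_{\mathfrak{B}}$ which is finite as an $R_p$-module;
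\item the action of $R_p$ on $H$ through the centre of $E_{\mathfrak{B}}$ agrees with its action through $R_p\to\tilde\T_{\mathfrak{m}}$.
\end{enumerate}
\end{enumerate}
\end{thm}
\begin{proof}
For (1), see \cite[Theorem 6.4.7]{Pan}, \cite[Theorem 7.3]{PT} and \cite{DS}. For (2), see \cite[Theorem 6.3.5]{Pan} and \cite[Theorems 1.2 and 1.3, and Section 7]{PT}.
\end{proof}

\subsection{Hecke algebras with fixed determinant}\label{fixeddet}
Fix an odd Dirichlet character $\omega$ modulo $p$ (modulo $4$ if $p=2$). Let $\Psi$ be the finite set of characters $\chi\omega^j$, where $\chi$ is a character modulo $N$ and $j\in\{0,1\}$. We assume that $E$ contains their values. An even character in $\mathcal{X}$ is the square of a character in $\mathcal{X}$. Therefore, for every $f\in\mathcal{N}$ there is $\nu\in\mathcal{X}$, depending only on $\det\rho_f$, with $\det(\rho_f\otimes\nu)\in\Psi$.

Fix $\psi\in\Psi$. Let $\mathcal{M}$ be the set of isomorphism classes of representations $\rho_f\otimes\nu$ of determinant $\psi$, where $f\in\mathcal{N}$ and $\nu\in\mathcal{X}$. We discard $\psi$ if $\mathcal{M}$ is empty. For $\rho\in\mathcal{M}$, let $\OO_\rho$ be the ring of integers of a finite extension of $E$ containing the traces of $\rho$. Put
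\[
t(g):=(\tr\rho(g))_{\rho}\in\prod_{\rho\in\mathcal{M}}\OO_\rho\qquad(g\in G_S).
\]
Let $\T$ be the closed $\OO$-subalgebra generated by $t(G_S)$, and let $\T_p\subset\T$ be the one generated by $t(G_p)$. The function $t$ is a continuous two-dimensional pseudorepresentation with determinant $\psi$. Over an algebraically closed field of characteristic zero, a pseudorepresentation is the trace of a unique semisimple representation \cite{Taylor}. So each point $x$ of $\T$ gives a representation $\rho_x$ with trace $x\circ t$. We regard $\mathcal{M}$ as a set of points of $\T$.

\subsection{Finiteness of $\T$ over $\T_p$}
We now transfer Theorem~\ref{pan} to $\T$. The argument for the finiteness follows \cite{Pan,PT}.

\begin{prop}\label{finite}
The ring $\T$ is a finite product of complete noetherian local rings with finite residue fields, and it is a finite $\T_p$-module. If $x$ is a point of $\T$ such that $\rho_x$ is irreducible and $\rho_x(I_p)$ is finite, then $\rho_x$ has finite image.
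\end{prop}
\begin{proof}
Every $f\in\mathcal{N}$ contributes an eigenclass to completed cohomology \cite{Emerton}. Multiplication by the classes in $\tilde H^0$ which are characters of the determinant twists its Galois representation by an arbitrary $\nu\in\mathcal{X}$. So every $\rho\in\mathcal{M}$ is attached to an eigenclass in $\tilde H^1(\OO)\otimes_{\OO}\Qpbar$. Normalizations do not matter here, because the set of all $\rho_f\otimes\nu$ is stable under duality and cyclotomic twists. We obtain a continuous map $\tilde\T\to\prod\OO_\rho$, whose image is $\T$ by compactness and Chebotarev's theorem. This proves the first assertion. The last one follows from Theorem~\ref{pan}(1), since a representation with finite image on $I_p$ is Hodge--Tate with weights zero.

The centre of $\GL_2(\Q_p)$ acts on all these eigenclasses by the same character $\zeta$, which is determined by $\psi$. Let $\mathfrak{m}$ be a maximal ideal of $\tilde\T$ with $\T_{\mathfrak{m}}\neq0$. Let $H$ be as in Theorem~\ref{pan}(2), and let $M$ be the corresponding $E_{\mathfrak{B}}$-module. Since $H$ is admissible, its socle has finite length, and hence so does the cosocle of $M$. By Nakayama's lemma, $M$ is finite over $E_{\mathfrak{B}}$ and therefore over $R_p$. By (c), the image $\T_H$ of $\tilde\T_{\mathfrak{m}}$ in $\End(H)$ is an $R_p$-subalgebra of $\End_{R_p}(M)$. So $\T_H$ is finite over $R_p$.

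An operator which kills $H$ kills the $\zeta$-part of $\tilde H^1(\OO)_{\mathfrak{m}}$, and so it kills our eigenclasses at $\mathfrak{m}$. Hence $\T_{\mathfrak{m}}$ is a quotient of $\T_H$. Finally, $R_p$ is topologically generated by traces and determinants, so its image in $\T_{\mathfrak{m}}$ is contained in that of $\T_p$. Thus each of the finitely many factors $\T_{\mathfrak{m}}$ is finite over $\T_p$.
\end{proof}

\section{Proof of Theorem~\ref{mainthm}}

We keep $\psi$ and $\T$ as above. By a \emph{family} we mean a quotient $A=\T/\mathfrak{q}$ which is a domain of characteristic zero and is not finite over $\OO$. It is a complete noetherian local ring. We write $L$ for an algebraic closure of its fraction field. For a quadratic extension $K/\Q_p$, and for a quadratic field $F$ unramified outside $S$, define the following ideals of $\T$:
\[
\mathfrak{d}_K:=\big(t(\sigma):\sigma\in G_p\setminus G_K\big),\qquad
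\mathfrak{c}_F:=\big(t(g):g\in G_S\setminus G_F\big).
\]

\subsection{Specializations of weight one}

\begin{lem}\label{characters}
Let $A$ be a family and let $H\subset G_p$ be an open subgroup. Suppose that $t|_H=\alpha+\beta$ in $A$, for two distinct characters $\alpha,\beta:H\to L^\times$. There is a complete noetherian local domain $B\subset L$, finite over $A$, such that $\alpha$ and $\beta$ are continuous characters with values in $B^\times$.
\end{lem}
\begin{proof}
The identity $t(\sigma)^2-t(\sigma^2)=2\psi(\sigma)$ gives $\alpha\beta=\psi|_H$. So the values of $\alpha$ and $\beta$ are integral over $A$. Choose $\sigma_0$ with $\delta:=\alpha(\sigma_0)-\beta(\sigma_0)\neq0$. Let $B$ be the integral closure of $A$ in $\mathrm{Frac}(A)(\alpha(\sigma_0))$. By Nagata's theorem $B$ is finite over $A$, and so it is a complete local domain. We have
\[
\delta\,\alpha(\sigma)=t(\sigma\sigma_0)-\beta(\sigma_0)t(\sigma).
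\]
Hence $\alpha(\sigma)\in B$. Multiplication by $\delta$ is a homeomorphism from the compact ring $B$ onto its image, so $\alpha$ is continuous. The same then holds for $\beta=\psi/\alpha$.
\end{proof}

Let $\Lambda:=\OO[[Y]]$. An element $u\in1+\mathfrak{m}_B$ makes $B$ a $\Lambda$-algebra through $Y\mapsto u-1$. We then call a point $x$ of $B$ \emph{special} if $x(u)$ is a root of unity.

\begin{lem}\label{weightone}
Let $A=\T/\mathfrak{q}$ be a family and let $B\supset A$ be a domain which is finite over $A$. Let $u\in1+\mathfrak{m}_B$, and assume that $B$ is finite over $\Lambda$.
\begin{enumerate}
\item The map $\Lambda\to B$ is injective, and there are infinitely many special points. A nonzero element of $B$ vanishes at only finitely many points.
\item Suppose that, for all but finitely many special points $x$, the representation $\rho_x$ is irreducible, and $\rho_x(I_p)$ is a finite group containing a matrix whose eigenvalues have ratio $x(u)$. Then $\mathfrak{c}_F\subset\mathfrak{q}$ for some quadratic field $F$ unramified outside $S$.
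\end{enumerate}
\end{lem}
\begin{proof}
The kernel of $\Lambda\to B$ is a prime ideal not containing $p$. If it were nonzero, then $B$ and $A$ would be finite over $\OO$. So the map is injective. Every point of $\Lambda$ therefore extends to $B$, in finitely many ways. In particular, every root of unity of $p$-power order is a value $x(u)$. A nonzero $b\in B$ divides a nonzero element of $\Lambda$, which has finitely many zeros by Weierstrass preparation. This proves (1).

For (2), Proposition~\ref{finite} shows that $\rho_x$ has finite image for almost all special $x$. Its projective image is then dihedral, $A_4$, $S_4$ or $A_5$, and it contains an element of the same order as $x(u)$. For almost all special $x$ this order exceeds $5$. Then the projective image is dihedral, and $\rho_x$ is induced from a quadratic field unramified outside $S$. One field $F$ occurs for infinitely many $x$. For $g\notin G_F$, the element $t(g)$ vanishes at all these points, so it is zero in $B$ by (1).
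\end{proof}

\subsection{The dihedral case}

\begin{prop}\label{dihedral}
Let $K/\Q_p$ be a quadratic extension, and let $A=\T/\mathfrak{q}$ be a family with $\mathfrak{d}_K\subset\mathfrak{q}$. There is an imaginary quadratic field $F$, unramified outside $S$, such that $F\otimes\Q_p=K$ and $\mathfrak{c}_F\subset\mathfrak{q}$. Moreover, $A$ has a point $x$ such that $\rho_x$ has finite image and $\rho_x|_{G_p}$ is irreducible.
\end{prop}
\begin{proof}
Consider the semisimple representation of $G_p$ over $L$ with trace $t$. Its trace vanishes outside $G_K$, so it is isomorphic to its twist by the quadratic character of $K/\Q_p$. Whether or not it is irreducible, it is therefore of the form $\Ind_{G_K}^{G_p}\alpha$. Let $\beta$ be the conjugate of $\alpha$, so that $t=\alpha+\beta$ and $\alpha\beta=\psi$ on $G_K$.

If $\alpha=\beta$, then $\alpha$ has finite order, because $\psi$ does. The image of $\T_p$ in $A$ is then finite over $\OO$, and by Proposition~\ref{finite} so is $A$. This is excluded. Hence $\alpha\neq\beta$, and Lemma~\ref{characters} gives a ring $B$.

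By local class field theory, we view $\alpha$ and $\beta$ as characters of $K^\times$, with $\beta(y)=\alpha(\bar y)$. Let $K^1$ be the group of elements of norm one. Choose $z\in K^1$ which topologically generates an open subgroup of $K^1$ isomorphic to $\Z_p$. Put
\[
u:=\alpha(z)/\beta(z)=\alpha(z^2)\in1+\mathfrak{m}_B.
\]
We claim that $B$ is finite over $\Lambda$. Since $y^2=(y\bar y)(y/\bar y)$, the norms and $K^1$ together generate a subgroup of finite index in $K^\times$. On the norms, $\alpha(y\bar y)=(\alpha\beta)(y)$ takes finitely many values. So $u^{\Z_p}$ has finite index in $\alpha(K^\times)$. The latter group is thus compact, and it equals both $\alpha(G_K)$ and $\beta(G_K)$. Its $\Lambda$-span is a finite $\Lambda$-subalgebra of $B$. This subalgebra is closed and contains $t(G_p)$, so it contains the image of $\T_p$. The claim now follows from Proposition~\ref{finite}.

Let $x$ be a special point with $x(u)\neq1$. Then $\alpha_x:=x\circ\alpha$ has finite order and differs from its conjugate. So $\Ind\alpha_x$ is irreducible with finite image. Comparing traces gives $\rho_x|_{G_p}\cong\Ind\alpha_x$. If $\gamma\in I_p\cap G_K$ corresponds to $z$, then the eigenvalues of $\rho_x(\gamma)$ have ratio $x(u)$. By Lemma~\ref{weightone}, $\mathfrak{c}_F\subset\mathfrak{q}$ for some quadratic field $F$. By Proposition~\ref{finite}, each of these $\rho_x$ has finite image, which gives the last assertion.

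It remains to identify $F$. Take a special point with $x(u)^2\neq1$, and write $\rho_x=\Ind_{G_F}^{G_S}\theta_x$. The subgroup $G_p\cap G_F$ has abelian image and contains $\gamma^2$. The matrix $\rho_x(\gamma^2)$ has distinct eigenvalues, and the elements of $G_p\setminus G_K$ exchange its eigenlines. So $G_p\cap G_F\subset G_K$, and equality holds because the index in $G_p$ is at most $2$. Thus $F\otimes\Q_p=K$, and we may assume that $\theta_x|_{G_K}=\alpha_x$.

Suppose that $F$ is real, and let $y_0$ be a unit of $F$ of norm one and infinite order. The values of $\theta_x$ are roots of unity whose reductions lie in the quadratic extension of the residue field of $A$. So the prime-to-$p$ part of the order of $\theta_x$ is bounded independently of $x$. At a finite place of $F$ not above $p$, the local units have finite maximal pro-$p$ quotient. Hence there is $n\geq1$, independent of $x$, such that $\theta_x^n$ is unramified at all places not above $p$, including the infinite ones. Global reciprocity gives $\alpha_x(y_0)^n=1$. This holds for infinitely many $x$, so $\alpha(y_0)^n=1$ in $B$. But $y_0$ topologically generates an open subgroup of $K^1$. Therefore $u$ is a root of unity, which contradicts the injectivity of $\Lambda\to B$.
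\end{proof}

\subsection{The split case}
Here the local representation has an unramified parameter in addition to the weight. As in \cite{GV}, the finiteness over $\Lambda$ comes from Hida theory.

\begin{prop}\label{split}
Let $\Sigma$ be the set of $\rho\in\mathcal{M}$ which come from non-CM forms and whose restriction to $G_p$ is a sum of two characters. Then $\Sigma$ is finite.
\end{prop}
\begin{proof}
Suppose not. Some irreducible component $\mathrm{Spec}\,A$ of the Zariski closure of $\Sigma$ contains infinitely many points of $\Sigma$, and they are dense in it. Then $A$ is a family. We replace $\Sigma$ by this set of points. By density, we have in $A$
\begin{equation}\label{commute}
t(g\sigma\tau)=t(g\tau\sigma)\qquad(g\in G_S,\ \sigma,\tau\in G_p).
\end{equation}
An irreducible representation spans the matrix algebra, on which the trace pairing is nondegenerate. So \eqref{commute} shows that $t|_{G_p}$ is the trace of a reducible representation over $L$, say $t|_{G_p}=\alpha+\beta$. We have $\alpha\neq\beta$, since $t^2-4\psi$ does not vanish identically on $G_p$ at a point of $\Sigma$. Let $B$ be as in Lemma~\ref{characters}. Choose $\gamma$ in the wild inertia group with $\varepsilon(\gamma)=1+2p$, and put $u:=\alpha(\gamma)/\beta(\gamma)\in1+\mathfrak{m}_B$.

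We show that $B$ is finite over $\Lambda$. Let $\rho=\rho_f\otimes\nu\in\Sigma$. The summand of $\rho_f|_{G_p}$ of Hodge--Tate weight zero has finite image on $I_p$. So $f$ has a twist $h\in\mathcal{N}$ for which this summand is unramified. By \cite{Saito}, $h$ is ordinary. If $x$ is a point of $B$ above $\rho$, then
\[
x(u)^{\pm1}=\det\rho_h(\gamma),\qquad x(s_\ell)=\frac{a_\ell(h)^2}{\det\rho_h(\Frob_\ell)},\qquad\text{where }s_\ell:=\frac{t(\Frob_\ell)^2}{\psi(\Frob_\ell)}
\]
and $\ell\notin S$. For every $p$, Hida's ordinary Hecke algebra of tame level $N$ is finite over the weight algebra $\Z_p[[Y]]$, where $1+Y$ specializes at $h$ to $\det\rho_h(\gamma)$; see \cite{Hida88,Wiles}. So there is a polynomial $P_\ell(Y,Z)\in\Z_p[[Y]][Z]$, monic in $Z$, such that
\[
b:=P_\ell(u-1,s_\ell)\,P_\ell(u^{-1}-1,s_\ell)
\]
vanishes at all points of $B$ above $\Sigma$. If $b$ were nonzero, it would divide a nonzero element of $A$, and this element would vanish on $\Sigma$. Hence $b=0$, and $t(\Frob_\ell)$ is integral over $\Lambda$.

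By Chebotarev's theorem, finitely many of the $t(\Frob_\ell)$ generate the finite $\OO$-algebra $A/\mathfrak{m}_A^2$, and so they generate $A$ topologically. The $\Lambda$-subalgebra of $B$ that they generate is finite over $\Lambda$, hence closed, and therefore contains $A$. So $B$ is finite over $\Lambda$.

The representations in $\Sigma$ are irreducible, so there are $g_1,\dots,g_4\in G_S$ with $\Delta:=\det(t(g_ig_j))\neq0$ in $A$. Almost all special points $x$ satisfy $x(\Delta)\neq0$ and $x(u)\neq1$. For these, $\rho_x$ is irreducible. By \eqref{commute}, $\rho_x(G_p)$ is abelian, and so $\rho_x|_{G_p}=\alpha_x\oplus\beta_x$. On $I_p$ these characters factor through $\varepsilon$, and $\varepsilon(\gamma)$ topologically generates an open subgroup of $\Z_p^\times$. Since $\alpha_x(\gamma)^2=\psi(\gamma)x(u)$ is a root of unity, $\rho_x(I_p)$ is finite. By Lemma~\ref{weightone}, some $\mathfrak{c}_F$ vanishes in $A$. So the points of $\Sigma$ come from CM forms, which is a contradiction.
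\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $f\in\mathcal{N}$ be non-CM and potentially abelian at $p$. Choose $\nu\in\mathcal{X}$ such that $\rho:=\rho_f\otimes\nu$ has determinant $\psi\in\Psi$. There are finitely many $\psi$, and we claim that there are finitely many possible $\rho$ for each of them.

By Lemma~\ref{dichotomy} and Proposition~\ref{split}, we may assume that $\rho|_{G_p}$ is induced from one of the finitely many quadratic extensions $K/\Q_p$. Then $\rho$ is a point of $\T/\mathfrak{q}$, for one of the finitely many primes $\mathfrak{q}$ which are minimal over $\mathfrak{d}_K$. If $\T/\mathfrak{q}$ were a family, $f$ would have CM by Proposition~\ref{dihedral}. So $\T/\mathfrak{q}$ is finite over $\OO$, and it has finitely many points. This proves the claim.

Finally, suppose that $\rho_f\otimes\nu\cong\rho_{f'}\otimes\nu'$. Comparing the Hodge--Tate weights $\{0,k-1\}$ and $\{0,k'-1\}$ shows that $\nu/\nu'$ has weight zero. So it has finite order, and $f'$ is the twist of $f$ by a Dirichlet character of $p$-power conductor.
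\end{proof}

\begin{proof}[Proof of Corollaries~\ref{limits} and~\ref{sardari}]
Corollary~\ref{limits} follows from Theorem~\ref{mainthm} and Lemma~\ref{selftwist}. If $f$ has level dividing $N$ and $a_p(f)=0$, then its Satake parameters at $p$ have ratio $-1$. So Corollary~\ref{limits} applies with $\eta$ unramified. Twisting does not change the weight, and hence the non-CM forms of this kind have bounded weight.

For the periodicity, recall that the CM newforms of weight $k\geq2$ correspond to the pairs $(F,\xi)$, where $F\subset\mathbb{C}$ is imaginary quadratic and $\xi$ is a primitive Hecke character with $\xi((a))=\xi_0(a)a^{k-1}$. Here $\xi_0$ is a primitive character of $(\OO_F/\mathfrak{f})^\times$. The level is $|d_F|\,\mathrm{Nr}(\mathfrak{f})$ and the nebentypus is $\eta_F\,\xi_0|_{\Z}$. If $p$ splits in $F$, then $a_p=\xi(\mathfrak{p})+\xi(\bar{\mathfrak{p}})$ is a $p$-adic unit, and if $p$ is inert then $a_p=0$. A given $\xi_0$ occurs if and only if $\xi_0(a)a^{k-1}=1$ for all $a\in\OO_F^\times$, and then the number of $\xi$ is the class number of $F$. This condition depends only on $k$ modulo $\#\OO_F^\times$, which divides $12$.
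\end{proof}

\section{Proof of Theorem~\ref{nonzero}}

We may assume that $\lambda$ is algebraic. In this section, $C$ denotes a constant which is independent of $k$ and $f$ and may change from line to line. We begin with two reductions. The first is immediate from the finiteness theorem of Pan and Pa\v{s}k\=unas--Tung, and shows that it is enough to count weights.

\begin{lem}\label{fibre}
For $k\geq2$, the multiplicity $m_p(a,k,\chi,N)$ of any $a\in\mathbb{C}$ is bounded in terms of $p$ and $N$.
\end{lem}
\begin{proof}
Twist all the newforms which contribute by the same $\nu$, as in Section~\ref{fixeddet}. We get distinct points of $\T$, and they agree on $\T_p$ by Theorem~\ref{blz}(1). So their number is at most the number of generators of $\T$ as a $\T_p$-module. The contribution of each newform is at most the number of divisors of $N$.
\end{proof}

\begin{lem}\label{gap}
Let $\Phi$ be a nonzero power series over a finite extension of $\Q_p$ which converges on the closed unit disc, and let $c>0$. There are $O(\log^*X)$ positive integers $k\leq X$ with $v_p(\Phi(k))\geq ck-C$.
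\end{lem}
\begin{proof}
By Weierstrass preparation, $\Phi(s)=\Phi_0(s)\prod_{i=1}^{r}(s-\kappa_i)$, where $\kappa_i\in\Z_p$ and $\Phi_0$ has no zero in $\Z_p$. By compactness, $v_p(\Phi_0)$ is bounded on $\Z_p$. So there is $c'>0$ such that every large $k$ in our set satisfies $v_p(k-\kappa_i)\geq c'k$ for some $i$. Let $k_1<k_2<\cdots$ be those which belong to the same $i$. Then $v_p(k_{j+1}-k_j)\geq c'k_j$, and so $k_{j+1}\geq p^{c'k_j}$. Hence $k_{j+2}\geq\exp(k_j)$ for large $j$, and the lemma follows.
\end{proof}

\subsection{A fixed eigenvalue}

\begin{thm}[Coleman]\label{coleman}
Fix a residue class modulo $2(p-1)$. There is a rigid analytic function $P(s,T)$ on the product of the closed unit disc and the affine line such that, for every integer $k$ in this class, $P(k,T)=\det(1-TU_p)$ on the overconvergent modular forms of weight $k$ and tame level $\Gamma_1(N)$.
\end{thm}
\begin{proof}
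See \cite{Coleman}, and \cite{Buzzard} for a treatment of all $p$ and $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nonzero}(1)]
We restrict $k$ to a class modulo $2(p-1)$. Since $P(s,0)=1$, we can write $P(s,T)=(1-\lambda T)^nP_0(s,T)$, where $P_0$ is analytic and $\Phi(s):=P_0(s,\lambda^{-1})$ is not identically zero.

Let $f$ be a newform of level dividing $N$ and large weight $k$ with $a_p(f)=\lambda$. The roots $\alpha,\beta$ of $Z^2-\lambda Z+\chi(p)p^{k-1}$ can be ordered so that $v_p(\alpha)=v_p(\lambda)$ and $v_p(\beta)=k-1-v_p(\lambda)$. A $p$-stabilization of $f$ has $U_p$-eigenvalue $\alpha$, so $P(k,\alpha^{-1})=0$. Since $\lambda-\alpha=\beta\neq0$, it follows that $P_0(k,\alpha^{-1})=0$. The function $P_0$ is Lipschitz on the polydisc $|s|\leq1$, $|T|\leq|\lambda^{-1}|$. Therefore
\[
v_p(\Phi(k))\geq v_p(\alpha^{-1}-\lambda^{-1})-C=k-1-3v_p(\lambda)-C.
\]
We conclude by Lemmas~\ref{fibre} and~\ref{gap}.
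\end{proof}

\subsection{The dihedral locus along the CM families}
Put $\mathfrak{d}:=\mathfrak{d}_{\Q_{p^2}}$. Let $\mathcal{F}$ be the finite set of imaginary quadratic fields which are unramified at the primes not dividing $N$ and in which $p$ is inert. Proposition~\ref{dihedral} describes the zero set of $\mathfrak{d}$. To avoid a loss in the exponents, we need a statement about the ideal itself.

\begin{prop}\label{scheme}
For every $w\in\T$, there are a nonzero polynomial $Q\in\OO[Z]$ and elements $b_F\in\T$ such that
\[
Q(w)-\sum_{F\in\mathcal{F}}b_F\in\mathfrak{d}\qquad\text{and}\qquad b_F\,\mathfrak{c}_F\subset\mathfrak{d}\quad(F\in\mathcal{F}).
\]
\end{prop}
\begin{proof}
Let $\mathfrak{a}:=\mathfrak{d}+\sum_{F\in\mathcal{F}}(\mathfrak{d}:\mathfrak{c}_F)$. It is enough to show that $(\T/\mathfrak{a})[1/p]$ has finite dimension over $E$. Indeed, $w$ then satisfies a nonzero polynomial in this ring, and we multiply that polynomial by a large power of $p$.

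If the dimension is infinite, there is a family $\T/\mathfrak{q}$ with $\mathfrak{a}\subset\mathfrak{q}$. Proposition~\ref{dihedral} gives a field $F\in\mathcal{F}$ and a point $x$ whose kernel $\mathfrak{p}$ contains $\mathfrak{a}+\mathfrak{c}_F$, such that $\rho_x$ has finite image and is irreducible on $G_p$. We will show that $\mathfrak{c}_F$ maps to zero in $(\T/\mathfrak{d})_{\mathfrak{p}}$. Since $\mathfrak{c}_F$ is finitely generated, this gives $(\mathfrak{d}:\mathfrak{c}_F)\not\subset\mathfrak{p}$, which is a contradiction.

We first recall the standard proof that the restriction map
\begin{equation}\label{restriction}
H^1(G_S,\ad\rho_x)\longrightarrow H^1(G_p,\ad\rho_x)
\end{equation}
is injective. Let $M$ be the number field cut out by $\rho_x$. A class in the kernel restricts over $M$ to a continuous $G_S$-equivariant homomorphism into a $p$-adic vector space. This homomorphism cuts out a $\Z_p^r$-extension of $M$, which is necessarily unramified outside $p$. It vanishes on one decomposition group above $p$, and so on all of them by equivariance. The class group of $M$ is finite, so $r=0$. The class is thus inflated from a finite group, and it is zero.

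By Krull's intersection theorem, it is enough to show that $\mathfrak{c}_F$ vanishes in $R:=(\T/\mathfrak{d})_{\mathfrak{p}}/\mathfrak{p}^n$ for each $n$. This is a finite-dimensional local $E$-algebra, and it contains a copy of its residue field. After extending scalars, we may assume that $\rho_x$ is defined over the residue field $E'$. The continuous pseudorepresentations $t$ and $\eta_Ft$ with values in $R$ both lift $\tr\rho_x$. They agree on $G_p$, because $\mathfrak{d}$ vanishes in $R$. Since $\rho_x|_{G_p}$ is absolutely irreducible, they are the traces of two deformations of $\rho_x$ to $R$ whose restrictions to $G_p$ are isomorphic \cite{Nyssen,Rouquier}.

Both $\rho_x$ and $\rho_x|_{G_p}$ have universal deformation rings over $E'$. By the injectivity of \eqref{restriction}, the local ring surjects onto the global one. So our two deformations are isomorphic, and $t=\eta_Ft$ in $R$. As $2$ is invertible in $R$, the ideal $\mathfrak{c}_F$ vanishes there.
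\end{proof}

\subsection{A fixed normalized eigenvalue}

\begin{proof}[Proof of Theorem~\ref{nonzero}(2)]
Choose $z\in1+p\Z_{p^2}$ of norm one with $z\neq1$, and choose $\gamma\in I_p$ with $\varepsilon_2(\gamma)=z$. Then $\varepsilon(\gamma)=1$, and so $\nu(\gamma)=1$ for all $\nu\in\mathcal{X}$. For each $\psi\in\Psi$, apply Proposition~\ref{scheme} to $w=t(\gamma)$ and obtain a polynomial $Q_\psi$. Put
\[
\Phi(s):=\prod_{\psi}Q_\psi\big(z^{s-1}+z^{1-s}\big).
\]
This power series converges on the closed unit disc. It is nonzero, because $z^{k-1}+z^{1-k}$ takes infinitely many values.

For a non-CM newform $f$ of level dividing $N$ and weight $k\geq2$, define
\[
c(f):=\max_{F\in\mathcal{F}}\ \min_{g\in G_S\setminus G_F}v_p(\tr\rho_f(g)),
\]
with $c(f):=0$ if $\mathcal{F}$ is empty. We claim that
\begin{equation}\label{ineq}
v_p(\Phi(k))\geq v_p(a_p(f))-\frac{k-2}{p-1}-c(f).
\end{equation}
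The left side is nonnegative, so we may assume that the number $e$ in Theorem~\ref{blz}(2) is positive. Let $x$ be the point of $\T$ given by a twist $\rho_f\otimes\nu$ of determinant $\psi$. By that theorem, all elements of $x(\mathfrak{d})$ have valuation at least $e$, and so does $x(w)-z^{k-1}-z^{1-k}$. The inclusion $b_F\mathfrak{c}_F\subset\mathfrak{d}$ gives $v_p(x(b_F))\geq e-c(f)$. Hence $Q_\psi(x(w))$ and $Q_\psi(z^{k-1}+z^{1-k})$ have valuation at least $e-c(f)$. The other factors of $\Phi(k)$ are integral, and \eqref{ineq} follows.

Now let $f$ be a newform of level dividing $N$, nebentypus $\chi$ and large weight $k$, with $a_p(f)=\lambda p^{(k-1)/2}$. Then $a_p(f)$ is neither zero nor a $p$-adic unit, so $f$ does not have CM. Every Galois conjugate $f'$ of $f$ satisfies
\begin{equation}\label{conjugates}
v_p(a_p(f'))\geq k/2-C.
\end{equation}

Suppose first that $p\geq5$, $N$ is squarefree and $\chi$ is trivial. Each $F\in\mathcal{F}$ is ramified at some prime $\ell\mid N$, and the inertia group at $\ell$ acts unipotently in $\rho_f$. So an element outside $G_F$ has trace $2$, and $c(f)=0$. By \eqref{ineq} and \eqref{conjugates},
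\[
v_p(\Phi(k))\geq\Big(\frac12-\frac1{p-1}\Big)k-C,
\]
and the coefficient of $k$ is positive.

Suppose next that $p\geq8N$. Let $n$ be the product of the distinct primes dividing $4N-1$. Then $n<p/2$, and $n$ is prime to $Np$. The discriminant of each $F\in\mathcal{F}$ divides $4N$, so $\eta_F(4N-1)=\eta_F(-1)=-1$. Hence some prime $\ell\mid n$ is inert in $F$. Since $a_n=\prod_{\ell\mid n}a_\ell$, we get
\[
c(f')\leq v_p(a_n(f'))
\]
for every conjugate $f'$ of $f$.

By Corollary~\ref{sardari}, applied to each prime $\ell\mid n$ in place of $p$, we have $a_n(f)\neq0$ when $k$ is large. By Deligne's bound, all conjugates of this algebraic integer have complex absolute value at most $Cn^{k/2}$. Its norm is a nonzero rational integer, whose valuation is at most the logarithm to base $p$ of its absolute value. So some conjugate $f'$ satisfies
\[
v_p(a_n(f'))\leq\frac{\log n}{2\log p}\,k+C.
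\]
Applying \eqref{ineq} and \eqref{conjugates} to $f'$, we obtain
\[
v_p(\Phi(k))\geq\Big(\frac12-\frac1{p-1}-\frac{\log n}{2\log p}\Big)k-C.
\]
Here $p\geq11$, so $p^{2/(p-1)}<2$ and $n<p/2<p^{1-2/(p-1)}$. Thus the coefficient of $k$ is again positive.

In both cases, Lemmas~\ref{fibre} and~\ref{gap} complete the proof.
\end{proof}

\end{document}
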